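\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\mean}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\|#1\|_{(p)}}

\begin{document}

\title{Superrigidity of $L_p$-multipliers and Hilbert transforms on higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

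\keywords{Fourier and Schur multipliers, Hilbert transforms, higher rank lattices, Bohr compactification}
\subjclass[2020]{Primary: 46L52, 43A22, 22E40}

\begin{abstract}
We determine the completely bounded Fourier multipliers on the non-commutative $L_p$-spaces of $\SL(n,\Z)$, $n\ge3$, up to symbols of density zero. For $p>4$, and for any given $p\neq2$ once $n$ is large, they are exactly the multipliers of the compact group $\SL(n,\widehat\Z)$. In particular, every idempotent multiplier is a union of congruence classes up to a set of density zero. More generally, on any lattice in a higher rank simple Lie group and for large $p$, every multiplier extends, up to such an error, to an almost everywhere continuous multiplier of the Bohr compactification. We also show that $\SL(n,\Z)$ carries a Hilbert transform which is bounded for all $1<p<\infty$. It is of arithmetic nature, and the classification shows that this is unavoidable.
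\end{abstract}

\maketitle

\section*{Introduction}

The Hilbert transform on the circle is the Fourier multiplier with symbol $-i\operatorname{sgn}$ on $\Z$. By the theorem of M. Riesz it is bounded on $L_p$ for $1<p<\infty$, although it is unbounded on $L_\infty$. Thus half-lines are idempotent multipliers of $L_p$. The idempotent multipliers of $L_\infty$ are much more rigid: by the theorems of Helson and Cohen, they are periodic outside a finite set \cite[Chapter 3]{Rudin}.

Hilbert transforms have been constructed on many non-abelian groups. Mei and Ricard \cite{MR} treated free products by means of a non-commutative Cotlar identity. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} treated groups acting on tree-like spaces, and Lu and Xia \cite{LX} treated Coxeter groups and groups acting on certain buildings. These constructions start from a wall which cuts a space into two halves. They do not reach $\SL(n,\Z)$ for $n\ge3$, and the existence of $L_p$-bounded Hilbert transforms on these groups is recorded as open in \cite[Section 3]{LX}.

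The goal of this paper is to answer this question by describing all completely bounded $L_p$-multipliers of a higher rank lattice, up to symbols of density zero. The description resembles Margulis' superrigidity theorem: every multiplier comes from a compact group in which the lattice is dense.

The rigidity of $L_p$-multipliers in higher rank was discovered by Lafforgue and de la Salle \cite{LdlS} and extended in \cite{dL,dLdlS}. These papers study multipliers of the ambient Lie group which are bi-invariant under a maximal compact subgroup, and deduce the failure of approximation properties. Parcet, de la Salle and Tablate \cite{PST} classified the idempotent multipliers of Lie groups near a smooth point of their boundary. For $p=\infty$, completely bounded multipliers are weakly almost periodic, so they have a unique invariant mean and an Eberlein decomposition. Haagerup, Knudby and de Laat \cite{HKdL} proved that this mean is weak$^*$ continuous on higher rank simple Lie groups, which they call property $(\mathrm T^*)$. For $p<\infty$ weak almost periodicity fails, as the sign function shows, and on free groups there is no invariant mean at all.

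Throughout, $1<p<\infty$, $p\ne2$, and $p'$ is the conjugate exponent. For a discrete group $\Gamma$, let $M_p(\Gamma)$ be the algebra of symbols $m$ for which $T_m:\lambda(g)\mapsto m(g)\lambda(g)$ is completely bounded on $L_p(\mathcal L\Gamma)$. It is contained in the algebra $\HS_p(\Gamma)$ of completely bounded Herz--Schur multipliers of the Schatten class $S_p$, whose norm we write $\nrm m$. For a compact group $K$ we write $\mathcal M_p(K)\subseteq L_\infty(K)$ for the corresponding algebra of measurable symbols. Precise definitions are given in Section \ref{sec:prelim}.

\subsection*{Multipliers on higher rank lattices}
Let $G$ be a connected simple Lie group with finite centre and real rank at least $2$, and let $\Gamma<G$ be a lattice. Fix a point $o$ in the symmetric space of $G$ and put
\[
B_T=\{\gamma\in\Gamma: d(o,\gamma o)\le T\},\qquad A_T(m)=\frac1{|B_T|}\sum_{\gamma\in B_T}m(\gamma).
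\]
We call a bounded function $m$ on $\Gamma$ \emph{negligible} if
\[
\lim_{T\to\infty}\ \sup_{g,h\in\Gamma}A_T\big(|m(g\cdot h)|^2\big)=0 .
\]
A set is negligible if its indicator function is. Let $\bG$ be the Bohr compactification of $\Gamma$. A bounded function on $\bG$ is \emph{Riemann integrable} if it is continuous at almost every point. Finally, let $p_G=2+2/k$, where $k\ge1$ is the largest integer such that the Lie algebra $\fg$ of $G$ contains $\mathfrak{sl}(2k+1,\R)$. If there is no such integer, let $p_G=12$.

\begin{thmA}
Suppose that $\max(p,p')>p_G$. Then the following statements hold.
\begin{enumerate}
\item[(i)] For every $m\in\HS_p(\Gamma)$ there is a Riemann integrable function $\widetilde m$ on $\bG$, unique up to null sets, such that $m-\widetilde m|_\Gamma$ is negligible.
\item[(ii)] The map $m\mapsto\widetilde m$ is a contractive algebra homomorphism from $\HS_p(\Gamma)$ onto $\mathcal M_p(\bG)$. It has an isometric linear right inverse.
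\item[(iii)] $A_T(m)\to\int_{\bG}\widetilde m$ as $T\to\infty$, uniformly on the unit ball of $\HS_p(\Gamma)$.
\end{enumerate}
\end{thmA}

No invariance, regularity or algebraic identity is assumed of $m$. The theorem applies in particular to every Fourier multiplier which is completely bounded for all $1<p<\infty$. A weaker form of almost periodicity holds with no restriction on the exponent.

\begin{thmB}
Let $p\ne2$, $D\ge1$ and $\eps\ge0$. Suppose that $g\in\Gamma$ satisfies $\|\sigma(g)-1\|\le\eps$ for every irreducible unitary representation $\sigma$ of $\Gamma$ of dimension at most $D$. Then every $m\in\HS_p(\Gamma)$ satisfies
\[
\limsup_{T\to\infty}A_T\big(|m(g\,\cdot)-m|^2\big)^{1/2}\le\big(\eps+2D^{-|\frac12-\frac1p|}\big)\nrm m .
\]
\end{thmB}

There are only finitely many such $\sigma$. For $\SL(n,\Z)$ the hypothesis holds with $\eps=0$ on a congruence subgroup which depends only on $n$ and $D$.

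\subsection*{Hilbert transforms on $\SL(n,\Z)$}
For $\Gamma=\SL(n,\Z)$ with $n\ge3$, we have $\bG=\SL(n,\widehat\Z)$ and $p_G=2+2/\lfloor\frac{n-1}2\rfloor\le4$. Write $\Gamma(N)$ for the principal congruence subgroup of level $N$.

\begin{thmC}
Let $\Gamma=\SL(n,\Z)$ with $n\ge3$. In (i) and (ii), suppose that $\max(p,p')>p_G$.
\begin{enumerate}
\item[(i)] There is a linear isometry $S$ from $\mathcal M_p(\SL(n,\widehat\Z))$ into $M_p(\Gamma)$, equipped with the completely bounded norm, such that
\[
M_p(\Gamma)=S\big(\mathcal M_p(\SL(n,\widehat\Z))\big)\oplus\{m\in M_p(\Gamma): m\text{ is negligible}\}.
\]
\item[(ii)] If $1_A\in\HS_p(\Gamma)$, there is an open set $U\subseteq\SL(n,\widehat\Z)$ with null boundary such that $A\mathbin{\triangle}(U\cap\Gamma)$ is negligible. So $A$ is a union of congruence classes up to a negligible set.
\item[(iii)] There is a symbol $h:\Gamma\to\{0,\pm1\}$ with $h(g^{-1})=-h(g)$ and $|h|=1$ on $\Gamma(3)\setminus\{e\}$, such that $T_h$ is completely bounded on $L_p(\mathcal L\Gamma)$ for all $1<p<\infty$ and is unbounded on $\mathcal L\Gamma$.
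\end{enumerate}
\end{thmC}

The operator $H=-iT_h$ has the algebraic properties of the classical Hilbert transform. It commutes with the adjoint, and $H^2=-1$ on the elements of trace zero in $L_p(\mathcal L\Gamma(3))$. So Hilbert transforms in this sense exist on $\SL(n,\Z)$. By (ii), every completely bounded sign symbol is given by congruence conditions up to a negligible set. In particular, neither a wall nor the Cotlar identity can produce one (Corollary \ref{cor:no}).

The proof of Theorem A has three steps. First, a Besicovitch construction gives a Mautner phenomenon for multipliers of $G$. Together with the estimates of \cite{LdlS,dL,dLdlS}, this produces an invariant mean on $\HS_p(\Gamma)$. Secondly, a Schatten norm estimate shows that multipliers are almost periodic with respect to this mean. Thirdly, a shattering argument shows that multipliers of a compact group are continuous almost everywhere.

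Several ideas are borrowed. Lemma \ref{lem:kakeya} adapts Fefferman's argument \cite{Fef} in the spirit of Kenig and Tomas \cite{KT}; for other uses of Kakeya sets in this subject see \cite{PR,PST,dlS}. The induction from $\Gamma$ to $G$ is Haagerup's, in the form used in \cite{LdlS}. The last two steps are analytic counterparts of regularity theorems for tame systems and for sets of finite VC-dimension \cite{Gl,FGJO,Si,CPT}. The symbol $h$ is modelled on Hilbert transforms over local fields \cite{Ph}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schur and Fourier multipliers}
For a kernel $M:X\times Y\to\C$, let $\nrm M$ be the supremum of the norms of the Schur multipliers $(M(x_i,y_j))_{i,j}$ on $S_p$. The supremum runs over all finite families $(x_i)$ in $X$ and $(y_j)$ in $Y$, with repetitions allowed. This is the completely bounded norm. We use the following standard facts freely; see \cite[Section 1]{LdlS}.
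\begin{itemize}
\item The norm is submultiplicative and dominates the supremum norm. It is unchanged by transposition, by complex conjugation and by replacing $p$ with $p'$.
\item It does not increase under pullback by maps $X'\to X$ and $Y'\to Y$, or under multiplication by a function of one variable which is bounded by $1$.
\item Bounds on it pass to averages and pointwise limits.
\item If $M$ is continuous on a product of compact spaces with Radon measures, then multiplication of integral kernels by $M$ has norm at most $\nrm M$ on $S_p$ \cite[Theorem 1.19]{LdlS}.
\end{itemize}
We write $q=\min(p,p')<2$.

For a function $\phi$ on a group, $\nrm\phi$ is the norm of the kernel $\phi(xy)$. It is invariant under left and right translations and under $\phi\mapsto\check\phi$, where $\check\phi(x)=\phi(x^{-1})$. For a locally compact group $G$, the algebra $\HS_p(G)$ consists of the continuous $\phi$ with $\nrm\phi<\infty$. For discrete groups one has $\nrm m\le\|T_m\|_{\mathrm{cb}}$, with equality if the group is amenable \cite{NR}.

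Let $K$ be a compact metrizable group. We define $\mathcal M_p(K)$ as the set of $F\in L_\infty(K)$ for which there is a constant $C$ such that, for every $N$, the Schur multiplier $(F(x_iy_j))_{i,j\le N}$ has norm at most $C$ on $S_p$ for almost all $(x_i)$ and $(y_j)$. The least such $C$ is the norm of $F$. For continuous $F$ it equals $\nrm F$. By Fubini's theorem, convolution with a probability density is contractive on $\mathcal M_p(K)$. Since $K$ is amenable, Schur and Fourier multipliers on $K$ correspond to each other \cite{CdlS}.

\subsection{Lie groups and lattices}
From now on $G$ and $\Gamma$ are as in the introduction. The algebra $\fg$ contains $\mathfrak{sl}(3,\R)$ or $\mathfrak{sp}(4,\R)$ \cite[Section 1.6]{BHV}. The following result is proved in \cite[Section 5]{LdlS} for $k=1$, in \cite[Section 4]{dLdlS} for general $k$, and in \cite[Proposition 3.2]{dL} for the symplectic group.

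\begin{thm}\label{thm:known}
Let $H=\SL(2k+1,\R)$ and $p>2+2/k$, or let $H=\mathrm{Sp}(4,\R)$ and $p>12$. Fix a maximal compact subgroup $K_H$. There are elements $a_t\to\infty$ in $H$ and numbers $\eps(t)\to0$ with the following property. For every $K_H$-bi-invariant $\psi\in\HS_p(H)$, the limit $\psi_\infty=\lim_t\psi(a_t)$ exists and $|\psi(a_t)-\psi_\infty|\le\eps(t)\nrm\psi$.
\end{thm}

Normalize the Haar measure so that $G/\Gamma$ has volume $1$, and put $G_T=\{g\in G:d(o,go)\le T\}$. By the Bishop--Gromov inequality, $\limsup_T\vol(G_{T+\delta})/\vol(G_{T-\delta})$ tends to $1$ as $\delta\to0$. Moreover $|B_T|\sim\vol(G_T)$ by \cite{EM}. Hence
\begin{equation}\label{eq:round}
\Delta(\delta):=\limsup_{T\to\infty}\frac{|B_{T+\delta}\setminus B_{T-\delta}|}{|B_T|}\longrightarrow0\qquad\text{as }\delta\to0 .
\end{equation}

\subsection{The Bohr compactification}
The compact group $\bG$ comes with a homomorphism $\Gamma\to\bG$ with dense image, through which every homomorphism from $\Gamma$ to a compact group factors. Composition with this map is written $F|_\Gamma$. Since $\Gamma$ has property (T), it has finitely many irreducible unitary representations of each finite dimension \cite{Wang}. So $\bG$ is metrizable. For $n\geq3$, every finite-dimensional unitary representation of $\SL(n,\Z)$ is trivial on a congruence subgroup \cite{BMS}. The Bohr compactification of $\SL(n,\Z)$ is therefore $\SL(n,\widehat\Z)$.

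Let $\mathcal P$ be the algebra of coefficients of finite-dimensional representations of $\bG$. Restriction maps $\mathcal P$ into $\HS_p(\Gamma)$. Fix an approximate identity $(\psi_j)$ consisting of probability densities in $\mathcal P$. If $\bG$ is profinite, we take normalized indicator functions of open normal subgroups.

\section{Multipliers on higher rank Lie groups}

\subsection{A Kakeya lemma}

\begin{lem}\label{lem:kakeya}
Let $\Psi:\R\to\C$ be continuous, and suppose that the kernel $M((a,s),(b,t))=\Psi(ab+s+t)$ on $\R^2\times\R^2$ satisfies $\nrm M<\infty$. Then $\Psi$ is constant.
\end{lem}

\begin{proof}
Given finitely many real numbers $b_j$, put $v_j=(b_j,1)$. Let $T_j$ be the Fourier multiplier on $\R^2$ with symbol $\Psi(\zeta\cdot v_j)$. We first show that for Schwartz functions $f_j,g_j$,
\begin{equation}\label{eq:meyer}
\Big|\sum_j\langle T_jf_j,g_j\rangle\Big|\le\nrm M\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_q\,\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{q'} .
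\end{equation}
Let $Q\subseteq\R^2$ be a square. For a matrix-valued function $f$, the operator on vector-valued $L_2(Q)$ with kernel $\widehat f(\xi-\eta)$ has $S_r$-norm at most $|Q|^{1/r}\|f\|_{L_r(\R^2;S_r)}$. This is immediate for $r=1$ and $r=\infty$, and follows for all $r$ by interpolation. Apply it to the rows $(f_j)$ and $(g_j)$, with $r=q$ and $r=q'$ respectively. The kernel $(\xi,(\eta,j))\mapsto\Psi((\xi-\eta)\cdot v_j)$ is a pullback of $M$. Therefore
\[
\Big|\sum_j\int\frac{|Q\cap(Q+\zeta)|}{|Q|}\,\Psi(\zeta\cdot v_j)\,\widehat f_j(\zeta)\,\overline{\widehat g_j(\zeta)}\,d\zeta\Big|
\]
is at most the right-hand side of \eqref{eq:meyer}. Letting $Q$ increase to $\R^2$ proves \eqref{eq:meyer}.

Suppose that $\Psi$ is not constant. Since $\Psi$ is bounded, its inverse Fourier transform $\kappa$ is a distribution which is not supported in $\{0\}$. The hypothesis is invariant under replacing $\Psi$ by $\Psi(\lambda\,\cdot)$ with $\lambda\ne0$, so we may assume that $9/4\in\operatorname{supp}\kappa$. Then there are $u\in C_c^\infty(0,\frac12)$ and $w\in C_c^\infty(2,3)$ with $c:=\langle\kappa*u,w\rangle\ne0$.

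We use Keich's form of the Besicovitch construction \cite{Ke}. For $\epsilon\in\{0,1\}^N$ put
\[
\ell_\epsilon(r)=\sum_{i=1}^N\epsilon_i2^{-i}\Big(r-\frac iN\Big),\qquad b_\epsilon=\sum_{i=1}^N\epsilon_i2^{-i}.
\]
Fix $\beta\in C_c^\infty(-\frac12,\frac12)$ with $\|\beta\|_2=1$, and define
\[
f_\epsilon(x,r)=u(r)\,\beta\big(2^N(x-\ell_\epsilon(r))\big),\qquad g_\epsilon(x,r)=w(r)\,\beta\big(2^N(x-\ell_\epsilon(r))\big).
\]
The operator $T_\epsilon$ is convolution with $\kappa$ in the direction $(b_\epsilon,1)$. Hence $\sum_\epsilon\langle T_\epsilon f_\epsilon,g_\epsilon\rangle=c$.

Let $r\in[2,3]$. If $\epsilon$ and $\epsilon'$ first differ at the index $i$, then
\[
|\ell_\epsilon(r)-\ell_{\epsilon'}(r)|\ge\Big(r-\frac iN\Big)\Big(2^{-i}-\sum_{i<l\le N}2^{-l}\Big)\ge2^{-N}.
\]
So the $g_\epsilon$ have disjoint supports of total area at most $1$. The last factor in \eqref{eq:meyer} is thus bounded independently of $N$.

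Now let $r\in[0,\frac12]$ and $i_0=\lfloor rN\rfloor$. The terms of $\ell_\epsilon(r)$ with $i>i_0$ contribute at most $2^{1-i_0}/N$ in absolute value, and there are $2^{i_0}$ choices for the other terms. So the union of the supports of the $f_\epsilon$ has area at most $4/N+2^{-N/2}$. Since $\sum_\epsilon\|f_\epsilon\|_2^2=\|u\|_2^2$, H\"older's inequality and \eqref{eq:meyer} give $|c|\lesssim N^{\frac12-\frac1q}$. As $N\to\infty$ this contradicts $c\ne0$.
\end{proof}

\subsection{The Mautner phenomenon}

\begin{lem}\label{lem:heis}
Let $\phi\in\HS_p(G)$ and $X,Y\in\fg$. Put $Z=[Y,X]$ and suppose that $[Y,Z]=0$. If $\phi$ is right invariant under $\exp(\R Y)$, then it is right invariant under $\exp(\R Z)$.
\end{lem}

\begin{proof}
Fix $g\in G$ and let $\delta>0$. Since $[Y,Z]=0$, we have
\[
\big(g\,e^{sZ}e^{aY/\delta}\big)\big(e^{\delta bX}e^{tZ}\big)=g\,e^{sZ}\,e^{\delta bX+abZ}\,e^{tZ}\,e^{aY/\delta}.
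\]
The first factor on the left depends only on $(a,s)$, and the second only on $(b,t)$. So the kernel $\phi(g\,e^{sZ}e^{\delta bX+abZ}e^{tZ})$ has norm at most $\nrm\phi$. As $\delta\to0$ it converges pointwise to $\Psi(ab+s+t)$, where $\Psi(r)=\phi(ge^{rZ})$. By Lemma \ref{lem:kakeya}, $\Psi$ is constant.
\end{proof}

Fix a Cartan decomposition $G=K\overline{A^+}K$. Let $\Sigma$ be the restricted root system and $\theta$ its highest root. The next proposition is where the rank assumption is used.

\begin{prop}\label{prop:mautner}
If $\phi\in\HS_p(G)$ is right invariant under $\exp(\fg_\theta)$, then $\phi$ is constant.
\end{prop}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra of the closed subgroup $\{x:\phi(\cdot\,x)=\phi\}$. Call two roots $\beta,\gamma$ \emph{linked} if $(\beta,\gamma)>0$ and at least one of them has maximal length. In that case $\fg_{\beta+\gamma}=0$.

Suppose that $\beta$ and $\gamma$ are linked and that $0\ne Y\in\mathfrak l\cap\fg_\beta$. There is an $\mathfrak{sl}_2$-triple consisting of $Y$, the coroot of $\beta$ and an element of $\fg_{-\beta}$ \cite[Proposition 6.52]{Kn}. In the module $\bigoplus_j\fg_{\gamma+j\beta}$, the space $\fg_\gamma$ is a weight space of positive weight. Hence $\fg_\gamma=[Y,\fg_{\gamma-\beta}]$. Since $[Y,\fg_\gamma]=0$, Lemma \ref{lem:heis} gives $\fg_\gamma\subseteq\mathfrak l$.

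The root spaces generate $\fg$, so it remains to show that the graph of linked roots is connected. Let $C$ be the component of $\theta$, which is a root of maximal length. Let $\beta\in C$ have maximal length, and let $\gamma$ be a root not orthogonal to $\beta$. Since $\Sigma$ is irreducible of rank at least $2$, the roots $\beta$, $\gamma$ and $s_\gamma\beta$ lie in a plane which meets $\Sigma$ in a system of type $A_2$, $B_2$, $BC_2$ or $G_2$. In each of these types, inspection shows that all roots are joined by chains of linked roots. So $\gamma$ and $s_\gamma\beta$ belong to $C$. It follows that $C$ contains the Weyl orbit of $\theta$. This orbit spans, so every root is non-orthogonal to one of its elements, and $C=\Sigma$.
\end{proof}

\subsection{Behaviour at infinity}
Call a bounded set $\mathcal F\subseteq\HS_p(G)$ \emph{admissible} if $\phi(xg)-\phi(g)$ and $\phi(gx)-\phi(g)$ tend to $0$ as $x\to e$, uniformly in $g\in G$ and $\phi\in\mathcal F$.

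\begin{prop}\label{prop:infty}
Let $\mathcal F$ be admissible.
\begin{enumerate}
\item[(i)] The differences $\phi(xg)-\phi(g)$ and $\phi(gx)-\phi(g)$ tend to $0$ as $g\to\infty$, uniformly in $\phi\in\mathcal F$ and in $x$ in a compact set.
\item[(ii)] If $\max(p,p')>p_G$, then $\phi(g)$ converges as $g\to\infty$, uniformly in $\phi\in\mathcal F$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Passing to $\check\phi$ exchanges the two differences, so we treat the first. Let $\phi_n\in\mathcal F$, let $(x_n)$ be bounded, and let $g_n=k_na_nk_n'\to\infty$ with $k_n,k_n'\in K$ and $a_n\in\overline{A^+}$. The functions $F_n(x)=\phi_n(xa_nk_n')$ are equicontinuous. Along a subsequence they converge locally uniformly to some $F\in\HS_p(G)$.

For $u\in\exp(\fg_\theta)$ we have $a_n^{-1}ua_n\to e$, because $\theta(\log a_n)\to\infty$. By admissibility,
\[
F_n(xu)-F_n(x)=\phi_n\big(xa_nk_n'\cdot k_n'^{-1}a_n^{-1}ua_nk_n'\big)-\phi_n(xa_nk_n')\longrightarrow0 .
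\]
So $F$ is constant by Proposition \ref{prop:mautner}. Therefore $\phi_n(x_ng_n)-\phi_n(g_n)=F_n(x_nk_n)-F_n(k_n)$ tends to $0$ along the subsequence. This proves (i).

(ii) We may assume that $p>p_G$. Then $G$ contains a closed connected subgroup $H'$ with finite centre which is locally isomorphic to a group $H$ as in Theorem \ref{thm:known}. A maximal compact subgroup $K'$ of $H'$ contains the centre. So $K'$-bi-invariant functions on $H'$ descend to the adjoint group and lift to $H$ with the same norm. Hence Theorem \ref{thm:known} holds for $H'$.

Let $\sigma_t$ be the law of $ka_tk'$, where $k$ and $k'$ are independent and Haar distributed in $K'$. These are compactly supported probability measures on $G$ whose supports go to infinity. For every $\phi\in\HS_p(G)$ the limit $P(\phi)=\lim_t\sigma_t(\phi)$ exists, and $|\sigma_t(\phi)-P(\phi)|\le\eps(t)\nrm\phi$.

Let $\phi\in\mathcal F$ and $g\in G$. By (i) we have $P(\phi(\cdot\,g))=P(\phi)$, and therefore
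\[
\Big|\int\phi(xg)\,d\sigma_t(x)-P(\phi)\Big|\le\eps(t)\nrm\phi .
\]
For fixed $t$, part (i) also shows that this integral minus $\phi(g)$ tends to $0$ as $g\to\infty$, uniformly on $\mathcal F$. Letting $t\to\infty$ gives $\phi(g)\to P(\phi)$ uniformly on $\mathcal F$.
\end{proof}

\section{Multipliers on higher rank lattices}

\subsection{Invariant means}

\begin{prop}\label{prop:mean}
The following statements hold.
\begin{enumerate}
\item[(i)] For every $p\ne2$, $g\in\Gamma$ and $m\in\HS_p(\Gamma)$, we have $A_T(m(g\,\cdot))-A_T(m)\to0$.
\item[(ii)] If $\max(p,p')>p_G$, then $A_T$ converges in the norm of $\HS_p(\Gamma)^*$ to a functional $\mean$ which is invariant under left and right translations and under inversion. In particular,
\begin{equation}\label{eq:unif}
\lim_{T\to\infty}\ \sup_{g,h\in\Gamma}\big|A_T(m(g\cdot h))-\mean(m)\big|=0\qquad\text{for all }m\in\HS_p(\Gamma).
\end{equation}
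\end{enumerate}
\end{prop}

\begin{proof}
Fix $g\in\Gamma$ and $\delta>0$. Choose a neighbourhood $O$ of $e$ in $G$ with $O^{-1}O\cap\Gamma=\{e\}$ and $O\cup g^{-1}Og\subseteq G_{\delta/2}$. Let $f\in C_c(O)$ be a probability density, and set
\[
\phi_m(x)=\sum_{\gamma\in\Gamma}m(\gamma)\int_Gf(z)f(x^{-1}z\gamma)\,dz .
\]
If $\Omega$ is a fundamental domain for $G/\Gamma$, then
\[
\phi_m(xy)=\int_\Omega\ \sum_{\gamma_1,\gamma_2\in\Gamma}m(\gamma_1^{-1}\gamma_2)\,f(xz\gamma_1)\,f(y^{-1}z\gamma_2)\,dz .
\]
For fixed $z$, each $x$ selects at most one $\gamma_1$ and each $y$ at most one $\gamma_2$. So the integrand is a pullback of the kernel of $m$, multiplied by a bounded function of $x$ and a bounded function of $y$. Hence $\nrm{\phi_m}\le\|f\|_\infty^2\nrm m$. We also have
\[
|\phi_m(xy)-\phi_m(y)|\le\|m\|_\infty\|f\|_\infty\|f(x\,\cdot)-f\|_1,\qquad \phi_m(x^{-1})=\phi_{\check m}(x).
\]
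Thus the family $\{\phi_m:\nrm m\le1\}$ is admissible.

Next, a change of variables gives
\[
\int_{G_T}\phi_m(gx)\,dx=\sum_{\gamma\in\Gamma}m(g\gamma)\iint f(z)f(y)\,1_{G_T}(g^{-1}zg\,\gamma\,y^{-1})\,dz\,dy .
\]
The double integral lies in $[0,1]$. It equals $1$ for $\gamma\in B_{T-\delta}$ and $0$ for $\gamma\notin B_{T+\delta}$. Hence
\begin{equation}\label{eq:compare}
\limsup_{T\to\infty}\ \sup_{\nrm m\le1}\Big|A_T(m(g\,\cdot))-\frac1{\vol(G_T)}\int_{G_T}\phi_m(gx)\,dx\Big|\le\Delta(\delta).
\end{equation}
The same inequality holds with $e$ in place of $g$.

By Proposition \ref{prop:infty}(i), the averages of $\phi_m(g\,\cdot)$ and $\phi_m$ over $G_T$ differ by $o(1)$. Letting $\delta\to0$ and using \eqref{eq:round} proves (i). In the situation of (ii), Proposition \ref{prop:infty}(ii) shows that the averages of $\phi_m$ over $G_T$ converge, uniformly for $\nrm m\le1$. By \eqref{eq:compare} and \eqref{eq:round}, $(A_T)$ is then Cauchy in $\HS_p(\Gamma)^*$. Its limit is left invariant by (i). It is invariant under inversion because $B_T=B_T^{-1}$, and so it is also right invariant. Finally, \eqref{eq:unif} holds because all translates of $m$ have the same norm and the same mean.
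\end{proof}

\subsection{Almost periodicity}
Let $p\neq2$, and let $\mean$ be the limit of $A_T$ along an arbitrary ultrafilter on which $T\to\infty$. By Proposition \ref{prop:mean}(i), $\mean$ is a left invariant mean on $\HS_p(\Gamma)$. Let $\mathcal H$ be the Hilbert space obtained from $\HS_p(\Gamma)$ and the form $\mean(m\overline{m'})$ by separation and completion. The group $\Gamma$ acts unitarily on $\mathcal H$ by $\pi(g)m=m(g^{-1}\cdot)$.

\begin{lem}\label{lem:compact}
The representation $\pi$ extends continuously to $\bG$. If $P_D$ is the projection onto the sum of the irreducible subrepresentations of dimension at most $D$, then
\[
\|m-P_Dm\|_{\mathcal H}\le D^{\frac12-\frac1q}\nrm m .
\]
\end{lem}

\begin{proof}
Assume that $\nrm m=1$. For a finitely supported probability measure $w$ on $\Gamma$, define a positive operator on $\mathcal H$ by
\[
\rho_w\xi=\sum_gw(g)\,\langle\xi,\pi(g)m\rangle\,\pi(g)m .
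\]
Consider the matrix $R_T=\big(w(g)^{1/2}\,m(g^{-1}\gamma)\,|B_T|^{-1/2}\big)_{g,\gamma}$ with columns indexed by $B_T$. It is the Schur product of the kernel of $m$ with a rank one matrix of norm $1$, so $\|R_T\|_q\le1$. Along the ultrafilter, $R_TR_T^*$ converges to the Gram matrix of the vectors $w(g)^{1/2}\pi(g)m$. This matrix has the same non-zero eigenvalues as $\rho_w$. Therefore
\begin{equation}\label{eq:trace}
\Tr\rho_w^{q/2}\le1 .
\end{equation}
In particular, the eigenvalues of $\rho_w$ beyond the $D$ largest are at most $D^{-2/q}$, and their sum is at most $D^{1-2/q}$.

Suppose that $N$ vectors in the orbit of $m$ are $\eps$-separated. Take $w$ uniform on the corresponding $N$ group elements, and choose $D$ with $D^{1-2/q}\le\eps^2/32$. The mean square distance from these vectors to the span of the top $D$ eigenvectors of $\rho_w$ is at most $\eps^2/32$. So at least half of them are within $\eps/4$ of this span. Their projections are $\eps/2$-separated in the unit ball of a space of dimension at most $D$. This bounds $N$ in terms of $\eps$ and $q$.

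Thus the orbit of $m$ is totally bounded. By density, so is every orbit in $\mathcal H$. The strong closure of $\pi(\Gamma)$ is then a compact group, and $\pi$ extends to $\bG$.

Let $w$ converge weakly to the Haar measure of $\bG$. Then $\rho_w$ converges in norm to an operator $\rho$ which commutes with $\pi$ and still satisfies \eqref{eq:trace}. On the range of $1-P_D$, every non-zero eigenvalue of $\rho$ has multiplicity greater than $D$, so it is at most $D^{-2/q}$. Hence $\|m-P_Dm\|_{\mathcal H}^2=\Tr(\rho(1-P_D))\le D^{1-2/q}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The hypothesis gives $\|(\pi(g^{-1})-1)P_D\|\le\eps$. By Lemma \ref{lem:compact},
\[
\mean\big(|m(g\,\cdot)-m|^2\big)^{1/2}\le\eps\|m\|_{\mathcal H}+2\|m-P_Dm\|_{\mathcal H}\le\big(\eps+2D^{\frac12-\frac1q}\big)\nrm m .
\]
The ultrafilter was arbitrary, and $\frac1q-\frac12=|\frac12-\frac1p|$.
\end{proof}

\subsection{Multipliers of compact groups}
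Let $K$ be a compact metrizable group. For a real function $F\in L_\infty(K)$, let $F^*(x)$ and $F_*(x)$ be its essential upper and lower limits at $x$. The function $F^*$ is upper semicontinuous, $F_*$ is lower semicontinuous, and $F_*\le F\le F^*$ almost everywhere.

\begin{prop}\label{prop:riemann}
If $F\in\mathcal M_p(K)$ is real, then $F_*=F^*$ almost everywhere.
\end{prop}

\begin{proof}
We may assume that $p>2$. Suppose that the conclusion fails. Then there are $\alpha<\beta$ and a closed set $D$ of positive measure, such that every neighbourhood of every point of $D$ meets both $E_0=\{F<\alpha\}$ and $E_1=\{F>\beta\}$ in sets of positive measure.

Fix $N$. Choose an open neighbourhood $W$ of $e$ such that $|D\setminus Dy^{-1}|<2^{-N}|D|$ for all $y\in W$. For a family $y=(y_\epsilon)_{\epsilon\in\{0,1\}^k}$ in $W$ and for $i\le k$, put
\[
\Phi_i(y)=\Big|\bigcap_{\epsilon}E_{\epsilon_i}\,y_\epsilon^{-1}\Big| .
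\]
This is a continuous function of $y$, since translation is continuous on $L_1(K)$.

We show by induction on $k\le N$ that some family satisfies $\Phi_i(y)>0$ for all $i\le k$. For $k=0$ there is nothing to prove. Let $(y_\epsilon)$ be such a family for some $k<N$. By continuity there is an open neighbourhood $V$ of $e$ with $y_\epsilon V\subseteq W$ and with the following property: every family $(y_{\epsilon\delta})$, indexed by $\epsilon\in\{0,1\}^k$ and $\delta\in\{0,1\}$, with $y_{\epsilon\delta}\in y_\epsilon V$, satisfies $\Phi_i>0$ for $i\le k$. The integral of $\Phi_{k+1}$ over all these families equals
\[
\int_K\ \prod_{\epsilon,\delta}|E_\delta\cap xy_\epsilon V|\,dx .
\]
The integrand is continuous. It is positive on $\bigcap_\epsilon Dy_\epsilon^{-1}$, which is non-empty by the choice of $W$. So $\Phi_{k+1}>0$ for one of these families, and the induction is complete.

For $k=N$, the condition $\Phi_1,\dots,\Phi_N>0$ holds on a non-empty open set of families. Hence the tuples $((x_i),(y_\epsilon))$ with $x_iy_\epsilon\in E_{\epsilon_i}$ for all $i$ and $\epsilon$ form a set of positive measure. The $N\times2^N$ matrix $(2\epsilon_i-1)_{i,\epsilon}$ has orthogonal rows, so its $S_p$-norm is $N^{1/p}2^{N/2}$. For a tuple as above, its Schur product with $\big(F(x_iy_\epsilon)-\frac{\alpha+\beta}2\big)_{i,\epsilon}$ has all entries at least $\frac{\beta-\alpha}2$. This product therefore has operator norm at least $\frac{\beta-\alpha}2N^{1/2}2^{N/2}$. We obtain
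\[
\Big\|F-\frac{\alpha+\beta}2\Big\|_{\mathcal M_p(K)}\ge\frac{\beta-\alpha}2\,N^{\frac12-\frac1p}
\]
for every $N$, which is a contradiction.
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$. For $F\in\mathcal M_p(\bG)$, define
\begin{equation}\label{eq:section}
F^\omega(x)=\lim_{j\to\omega}\psi_j*F(x)\quad(x\in\bG),\qquad SF=F^\omega|_\Gamma .
\end{equation}
If $F$ is real, then $F_*\le F^\omega\le F^*$ everywhere. Apply Proposition \ref{prop:riemann} to the real and imaginary parts of $F$. It shows that $F^\omega$ is a Riemann integrable representative of $F$. Being a pointwise limit of the functions $\psi_j*F$, it satisfies $\nrm{SF}\le\|F\|_{\mathcal M_p(\bG)}$.

\subsection{Extension to the Bohr compactification}

\begin{proof}[Proof of Theorem A]
Let $\mean$ be as in Proposition \ref{prop:mean}(ii). By invariance, $\mean$ vanishes on the coefficients of non-trivial irreducible representations. So it agrees with the Haar integral on $\mathcal P$. Thus the balls $B_T$ equidistribute in $\bG$, and
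\begin{equation}\label{eq:equi}
A_T(F|_\Gamma)\longrightarrow\int_{\bG}F\qquad\text{for every Riemann integrable }F .
\end{equation}
In particular, a Riemann integrable function with negligible restriction to $\Gamma$ vanishes almost everywhere. This gives the uniqueness in (i).

Let $m\in\HS_p(\Gamma)$, and define
\[
m_{j,T}(x)=\frac1{|B_T|}\sum_{g\in B_T}\psi_j(g)\,m(g^{-1}x),\qquad x\in\Gamma .
\]
The functions $g\mapsto\psi_j(g)m(g^{-1}x)$ are bounded in $\HS_p(\Gamma)$ uniformly in $x$. By Proposition \ref{prop:mean}(ii), $m_{j,T}$ therefore converges uniformly on $\Gamma$, as $T\to\infty$, to
\[
m_j(x)=\mean\big(g\mapsto\psi_j(g)m(g^{-1}x)\big)=\mean\big(y\mapsto\psi_j(xy^{-1})m(y)\big).
\]
The second expression shows that $m_j\in\mathcal P$. Each $m_{j,T}$ is a positive combination of translates of $m$, with total mass tending to $1$. Hence $\nrm{m_j}\le\nrm m$ on $\Gamma$, and by continuity also on $\bG$.

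In $\mathcal H$, Lemma \ref{lem:compact} and equidistribution give
\[
m_j=\lim_T\frac1{|B_T|}\sum_{g\in B_T}\psi_j(g)\,\pi(g)m=\int_{\bG}\psi_j(k)\,\pi(k)m\,dk .
\]
It follows that $m_j\to m$ in $\mathcal H$. On $\mathcal P$ the norms of $\mathcal H$ and $L_2(\bG)$ agree, so $m_j$ converges in $L_2(\bG)$ to some $F$. A subsequence converges almost everywhere. Therefore $F\in\mathcal M_p(\bG)$ and $\|F\|_{\mathcal M_p(\bG)}\le\nrm m$.

Put $\widetilde m=F^\omega$. By \eqref{eq:equi},
\[
\mean\big(|SF-m_j|^2\big)=\int_{\bG}|F-m_j|^2\longrightarrow0 .
\]
Hence $\mean(|m-SF|^2)=0$. Since $|m-SF|^2\in\HS_p(\Gamma)$, \eqref{eq:unif} shows that $m-SF$ is negligible. This proves (i).

Negligible functions form an ideal in $\ell_\infty(\Gamma)$, and Riemann integrable functions form an algebra. By uniqueness, $m\mapsto\widetilde m$ is therefore a homomorphism, and we have seen that it is contractive. Uniqueness also gives $\widetilde{SF}=F$ for every $F\in\mathcal M_p(\bG)$. Since $S$ is contractive too, it is an isometric right inverse. This proves (ii). Finally, $\mean(m)=\mean(\widetilde m|_\Gamma)=\int\widetilde m$ by \eqref{eq:equi}, so (iii) follows from Proposition \ref{prop:mean}(ii).
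\end{proof}

\section{Hilbert transforms on $\SL(n,\Z)$}

\subsection{The classification}

\begin{proof}[Proof of Theorem C(i) and (ii)]
(i) By Theorem A and the inequality $\nrm m\le\|T_m\|_{\mathrm{cb}}$, it suffices to prove that $\|T_{SF}\|_{\mathrm{cb}}\le\|F\|_{\mathcal M_p(\bG)}$. By \eqref{eq:section}, it is enough to prove this bound for each symbol $\psi=\psi_j*F$.

The symbol $\psi$ factors through $Q_N=\SL(n,\Z/N\Z)$ for all sufficiently divisible $N$. On the finite group $Q_N$, the completely bounded norm of $T_\psi$ equals $\nrm\psi\le\|F\|_{\mathcal M_p(\bG)}$. Let $x$ be a finite sum $\sum_ga_g\otimes\lambda(g)$ with matrix coefficients, and let $x_N$ be its image over $Q_N$. The elements $x_N^*x_N$ are uniformly bounded, and their moments converge to those of $x^*x$ as $N\to\infty$. So $\|x_N\|_p\to\|x\|_p$, and the same holds for $T_\psi x$. Since $(T_\psi x)_N=T_\psi(x_N)$, the bound follows.

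(ii) The function $F=\widetilde{1_A}$ takes the values $0$ and $1$ almost everywhere. The sets $U=\{F_*=1\}$ and $U'=\{F^*=0\}$ are open and disjoint. By Proposition \ref{prop:riemann}, the complement $Z$ of $U\cup U'$ is a closed null set. It contains the boundary of $U$, and $F^\omega=1_U$ outside $Z$. The function $1_Z$ is dominated by elements of $\mathcal P$ with arbitrarily small integral, so $Z\cap\Gamma$ is negligible by \eqref{eq:unif}. Hence $1_A-1_{U\cap\Gamma}$ is negligible.
\end{proof}

\begin{rem}
The proof shows that every $m\in\HS_p(\SL(n,\Z))$ agrees, up to a negligible symbol, with a Fourier multiplier of completely bounded norm at most $\nrm m$. So in the range of Theorem A, Fourier--Schur transference holds modulo negligible symbols. Exact transference fails on free groups \cite{GPPW}.
\end{rem}

\subsection{The arithmetic Hilbert transform}
Let $V=M_n(\Z/3\Z)$. For $0\ne X\in V$, let $s(X)\in\{\pm1\}$ be the first non-zero entry of $X$ in some fixed ordering of the entries, and put $s(0)=0$. Every $g\in\Gamma(3)\setminus\{e\}$ can be written uniquely as $g=I+3^kX$ with $k\ge1$ and $X\not\equiv0\pmod3$. Define
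\[
h(g)=s(X\bmod3),
\]
and set $h=0$ at $e$ and outside $\Gamma(3)$.

\begin{proof}[Proof of Theorem C(iii)]
For $k\ge1$, the map $\nu_k:I+3^kX\mapsto X\bmod3$ is a homomorphism from $\Gamma(3^k)$ to $V$ with kernel $\Gamma(3^{k+1})$. Since $s$ is odd, we get $h(g^{-1})=-h(g)$.

By duality we may assume that $p\ge2$. Let $x$ be a finite sum with coefficients in $M_d(\C)$. Let $E_k$ be the conditional expectation onto $\mathcal N_k=M_d(\C)\otimes\mathcal L\Gamma(3^k)$, and put $d_k=E_kx-E_{k+1}x$. For a character $\chi$ of $V$, the character $\chi\circ\nu_k$ defines an automorphism $\alpha_{k,\chi}$ of $\mathcal N_k$. Writing $s=\sum_\chi c_\chi\chi$, we have
\[
T_hx=\sum_\chi c_\chi\sum_{k\ge1}\alpha_{k,\chi}(d_k).
\]
The average of $\alpha_{k,\chi}$ over $\chi$ is $E_{k+1}$. Hence $\alpha_{k,\chi}(y)\le|V|\,E_{k+1}(y)$ for every positive $y\in\mathcal N_k$.

For fixed $\chi$, the sequence $(\alpha_{k,\chi}(d_k))_k$ is a finite martingale difference sequence for the decreasing filtration $(\mathcal N_k)$. The dual Doob inequality \cite{Ju} and the Burkholder--Gundy inequality \cite{PX} give
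\[
\Big\|\sum_k|\alpha_{k,\chi}(d_k)|^2\Big\|_{p/2}\le|V|\,\Big\|\sum_kE_{k+1}|d_k|^2\Big\|_{p/2}\lesssim\Big\|\sum_k|d_k|^2\Big\|_{p/2}\lesssim\|x\|_p^2 .
\]
The same bound holds for the adjoints. A second application of \cite{PX} gives $\|T_hx\|_p\lesssim\|x\|_p$, with a constant depending only on $n$ and $p$.

Finally, suppose that $T_h$ is bounded on $\mathcal L\Gamma$, and let $u=I+3e_{12}$. Then $j\mapsto h(u^j)$ is a Fourier--Stieltjes transform on $\Z$ with finitely many values. So it is periodic outside a finite set \cite[Chapter 3]{Rudin}. Taking for $j$ a large multiple of the period contradicts $h(u^{2j})=-h(u^j)\ne0$.
\end{proof}

The extension $\widetilde h$ is given by the same formula on $\SL(n,\widehat\Z)$, and it is essentially discontinuous at the identity. So Riemann integrability cannot be improved to continuity in Theorem A.

\subsection{Walls, Cotlar identities and the range of exponents}
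Let $\Gamma$ again be a lattice in $G$.

\begin{cor}\label{cor:no}
Suppose that $\max(p,p')>p_G$.
\begin{enumerate}
\item[(i)] If $1_A\in\HS_p(\Gamma)$ and $A$ contains a translate of every ball $B_T$, then $\Gamma\setminus A$ is negligible. In particular, $A$ and its complement cannot both contain arbitrarily large balls.
\item[(ii)] Let $\Gamma_0<\Gamma$ have infinite index, and let $m\in\HS_p(\Gamma)$ satisfy the Cotlar identity
\[
(m(g)-m(\gamma))\,(m(g^{-1}\gamma)-m(g^{-1}))=0\qquad(g\in\Gamma\setminus\Gamma_0,\ \gamma\in\Gamma).
\]
Then $m$ is constant up to a negligible symbol.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By \eqref{eq:unif}, the hypothesis gives $\mean(1_A)=1$. A second use of \eqref{eq:unif} shows that $\Gamma\setminus A$ is negligible.

(ii) The function $1_{\Gamma_0}\in\HS_p(\Gamma)$ has infinitely many disjointly supported translates, so it has mean zero. Suppose that $F=\widetilde m$ is not almost everywhere constant, and write $E_a=\{F=a\}$. Apply the homomorphism of Theorem A in the variable $\gamma$. For $g\notin\Gamma_0$ we obtain, up to null sets,
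\begin{equation}\label{eq:cover}
E_{m(g)}\cup gE_{m(g^{-1})}=\bG .
\end{equation}
If $m(g)=m(g^{-1})=a$, then $|E_a|\ge\frac12$, and the complement of $E_a$ has positive measure and is essentially disjoint from its translate by $g$. There are at most two values $a$ with $|E_a|\ge\frac12$. By continuity of translation, this case therefore cannot occur for $g$ in a small open neighbourhood $W$ of $e$ in $\bG$.

So for $g\in(W\cap\Gamma)\setminus\Gamma_0$ we have $m(g)\ne m(g^{-1})$. Then \eqref{eq:cover} forces $F$ to take exactly these two values and to be left invariant under $g$. Such elements $g$ have positive lower density in every non-empty open subset of $W$, so they are dense in $W$. Hence $F$ is constant on the open subgroup $N$ generated by $W$, and $(m-\check m)1_{N\cap\Gamma}$ is negligible. But $|m-\check m|$ equals a fixed positive number on $(W\cap\Gamma)\setminus\Gamma_0$, which has positive lower density. This is a contradiction.
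\end{proof}

\begin{rem}
The rank assumption is needed. On a non-abelian free group, the indicator functions of the sets of reduced words with a given prefix are multipliers \cite{MR}. An invariant mean on them would give an invariant probability measure on the boundary, which does not exist.
\end{rem}

\begin{rem}
For lattices in $\SL(3,\R)$, the range of exponents in Theorem A is sharp. By the recent preprint \cite{SL3}, for $4/3\le p\le4$ there is a bounded net in $\HS_p(\Gamma)$ which consists of functions vanishing at infinity and converges pointwise to $1$. These functions are negligible, so Theorem A(iii) fails. Theorem B still holds in this range. We have not determined whether Theorem C(ii) does, and we make no claim about the structure of negligible multipliers.
\end{rem}

\end{document}
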